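# Proof of the clustered Hajós conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no subdivision of $K_{s+1}$ can be coloured with $s$ colours so that every monochromatic component has size bounded in terms of $s$. The number of colours is optimal; the best previous bound was $4s-5$. The result holds for list colouring, so it also gives the list version of the clustered Hadwiger conjecture.

## 1. Introduction

A vertex colouring has *clustering* $C$ if every monochromatic component has at most $C$ vertices. A graph is *$s$-choosable with clustering $C$* if it has such a colouring from every assignment of lists of size $s$.

Hajós conjectured that graphs with no $K_{s+1}$-subdivision are properly $s$-colourable, and Catlin [2] disproved this. Their maximum chromatic number is $\Theta(s^2/\log s)$, by results of Erdős and Fajtlowicz [12] and Liu [14]. The clustered Hajós conjecture says that $s$ colours do suffice if bounded clustering is allowed. The best previous results are as follows.

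* Liu and Wood [16] proved that $4s-5$ colours suffice for $s\ge2$. They obtained $s+1$ colours if some fixed minor is also excluded, and $s$ colours if the treewidth is bounded.
* Dujmović, Esperet, Morin and Wood [6] proved the clustered Hadwiger conjecture: $s$ colours suffice under the stronger hypothesis that there is no $K_{s+1}$ *minor*.
* Dvořák and Norin [8] proved the list version of the latter result for bounded treewidth and for $s\le8$. They announced the general case in 2017, but to my knowledge no proof has appeared.

We prove the conjecture, in its list form.

**Theorem 1.** *For every $s\ge1$ there is $C$ such that every graph with no $K_{s+1}$-subdivision is $s$-choosable with clustering $C$.*

The number $s$ is optimal even without lists, since graphs of treewidth $s-1$ can require $s$ colours for any fixed clustering (see [6]).

The proof combines a structure theorem with a colouring theorem. Fix $s\ge4$. Write $N(D)$ for the set of vertices outside $D$ with a neighbour in $D$. A nonempty vertex set $D$ is an *island* if

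$$|N(D)|\le s+2\quad\text{and every vertex of $D$ has at most $s-1$ neighbours outside $D$.}$$

This adapts a notion from [13, 8]. There, islands have bounded size; here, only their boundary is bounded.

**Theorem 2.** *For all $s\ge4$ and $k$ there are $h,t$ with the following property. If $G$ has no $K_{s+1}$-subdivision and some set $X$ of at most $k$ vertices meets every island, then $G$ has no $K_h$ minor and no $K_{s-2,t}$ subgraph.*

The starting point is the proof of the Grohe–Marx structure theorem by Erde and Weißauer. They show that a large clique minor which cannot be separated from an $s(s+1)$-block yields a $K_{s+1}$-subdivision [11, Lemma 8]. Section 3 obtains the subdivision under the optimal connectivity assumption.

Suppose that $X\subseteq V(G)$ is coloured and the other vertices have lists. A *$C$-extension* is a colouring of $G-X$ from its lists, with clustering $C$, in which no vertex has the colour of a neighbour in $X$.

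**Theorem 3.** *For all $a,h,t\ge1$ and $k\ge0$ there is $C$ with the following property. Let $G$ have no $K_h$ minor and no $K_{a,t}$ subgraph, and let $X$ be a set of at most $k$ vertices. Suppose that every vertex outside $X$ has a list of size $a+2$ and at most $a+1$ neighbours in $X$. Then every colouring of $X$ has a $C$-extension.*

For $X=\emptyset$, the case of identical lists is a theorem of Liu and Wood [17], and the case $a=1$ is due to Crouch and Liu [4]. We do not use these results or those of [6, 16].

All graphs are finite and simple. We write $N^r[R]$ for the set of vertices at distance at most $r$ from $R$. The diameter of a vertex set is measured in the whole graph.

## 2. Theorems 2 and 3 imply Theorem 1

For $s\le3$, graphs with no $K_{s+1}$-subdivision are well known to be $(s-1)$-degenerate, so they are properly $s$-choosable. Let $s\ge4$. Take $h,t$ from Theorem 2 with $k=s+3$, and then take $C$ from Theorem 3 with $a=s-2$. We prove the following statement, whose case $X=\emptyset$ is Theorem 1.

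> Let $G$ have no $K_{s+1}$-subdivision, and let $|X|\le s+2$. If every vertex outside $X$ has a list of size $s$ and at most $s-1$ neighbours in $X$, then every colouring of $X$ has a $C$-extension.

Use induction on $|V(G)\setminus X|$, the empty case being trivial. Pick $v\notin X$. If $X\cup\{v\}$ meets every island, Theorems 2 and 3 give the extension.

Otherwise, let $D$ be an island disjoint from $X\cup\{v\}$. Apply induction to $G-D$ with precoloured set $X$. Then apply induction to $G[D\cup N(D)]$ with precoloured set $N(D)$. No edge leaving $D$ is monochromatic, so the two colourings together form a $C$-extension. ∎

## 3. Large clique minors

Every nonempty set with at most $s-1$ neighbours is an island. The next lemma therefore gives the first half of Theorem 2.

**Lemma 4.** *For all $s\ge4$ and $k$ there is $h$ with the following property. Suppose that $G$ has a $K_h$ minor, and that a set $X$ of at most $k$ vertices meets every nonempty set $D$ with $|N(D)|\le s-1$. Then $G$ has a $K_{s+1}$-subdivision.*

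In an $s$-connected graph, any $s$ vertices can serve as $X$. Hence *every $s$-connected graph with a sufficiently large clique minor has a $K_{s+1}$-subdivision*. Random $(s-1)$-regular graphs show that the connectivity cannot be lowered. For graphs of bounded maximum degree, this consequence was proved in [3].

Fix the $h$ branch sets of a $K_h$ minor in $G$. For $|W|<h$, let $M(W)$ be the component of $G-W$ containing the branch sets disjoint from $W$. We use three definitions.

* A set $F\subseteq V(G)\setminus Z$ is *$Z$-free* if it meets $M(Z\cup W)$ whenever $|W|<|F|$.
* A set $Z$ is *$j$-cutting* if every $v\notin Z$ lies outside $M(Z\cup Q)$ for some $Q\not\ni v$ with $|Q|\le j$.
* A *$j$-star* consists of a vertex, its centre, and $j-1$ of its neighbours.

We need two published results.

**(RS)** (Robertson and Seymour [20, (5.4)].) Let $Q$ be a set of $p$ vertices in a graph that has a clique minor with at least $2p$ branch sets. Suppose there is no separation $(A,B)$ of order less than $p$ with $Q\subseteq A$ and some branch set disjoint from $A$. Then any disjoint pairs of vertices of $Q$ can be joined by disjoint paths with no other vertices in $Q$.

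**(LT)** (Liu and Thomas [15, Theorem 3.4].) There is a function $f$ such that, for $n,j\ge1$ and $h\ge|Z|+f(n,j)$, one of the following holds:

1. $G-Z$ has $n$ disjoint $j$-stars whose union is $Z$-free.
2. There is a $(j-1)$-cutting set $Z'\supseteq Z$ with $|Z'|\le|Z|+f(n,j)$.

This is their theorem applied to the tangle of $G-Z$ defined by the clique minor. They treat vertices of degree at least $j-1$. For any other vertex, its neighbourhood serves as $Q$.

**Proof of Lemma 4.** Put $z_s=k$. For $j=s,\dots,1$, put
$$n_j=2^{z_j}(s+1)^2,\qquad z_{j-1}=z_j+f(n_j,j).$$
Let $h=z_0+3sn_1$.

Starting with $Z=X$, apply (LT) for $j=s,s-1,\dots$, replacing $Z$ by $Z'$ until the first outcome occurs. It must occur, since no set of size less than $h$ is $0$-cutting. We obtain $j\in\{1,\dots,s\}$, a set $Z\supseteq X$ of size at most $z_j$, and $n=n_j$ disjoint $j$-stars whose union $F$ is $Z$-free. Let their centres be $v_1,\dots,v_n$. If $j<s$, then $Z$ is also $j$-cutting.

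Suppose $j=s$. By freeness, (RS) applies to $F$ in $G-Z$. Take $s+1$ stars and join every two by a path, using each of their vertices as an end once. Adding the edges of the stars gives a $K_{s+1}$-subdivision.

Now suppose $j<s$. Choose a smallest set $Q_i\not\ni v_i$ with $v_i\notin M(Z\cup Q_i)$, so that $|Q_i|\le j$. Let $D_i$ be the component of $G-Z-Q_i$ containing $v_i$. By minimality, $Q_i=N(D_i)\setminus Z$. Put $D=\bigcup_iD_i$ and $Q=N(D)\setminus Z\subseteq\bigcup_iQ_i$. Then
$$M(Z\cup W)\text{ meets }Q\text{ whenever }|W|<nj.\tag{1}$$
Indeed, $M(Z\cup W)$ meets $F\subseteq D\cup Q$. It also contains a branch set avoiding all the $Q_i$, and that branch set is disjoint from $D$. Being connected, $M(Z\cup W)$ meets $Q$.

By (1) we have $|Q|\ge nj$, since otherwise we could take $W=Q$. Thus the $Q_i$ are pairwise disjoint, have size $j$, and have union $Q$. Consequently the $D_i$ are distinct components of $G-Z-Q$.

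A *fan at $v_i$* is a family of paths from $v_i$ to $N(D_i)$, disjoint except at $v_i$, with interiors in $D_i$. By Menger's theorem and the minimality of $Q_i$, there is a fan with end set $Q_i$. There is also a fan with $s$ paths. Otherwise Menger's theorem would give a nonempty subset of $D_i$ with at most $s-1$ neighbours, and this set would avoid $X$.

The end sets of fans are the independent sets of a matroid [19]. So there is a fan with end set $Q_i\cup P_i$, where $P_i\subseteq Z$ and $|P_i|=s-j$. After renumbering, we may assume that $P_i=P$ for all $i\le(s+1)^2$.

Take $P\cup\{v_1,\dots,v_{j+1}\}$ as the $s+1$ branch vertices. The fans join each of these $v_i$ to all of $P$. Join each pair in $P$ through a further fan of its own. It remains to join every two of $Q_1,\dots,Q_{j+1}$ by disjoint paths in $G-Z-D$.

These paths exist by (RS). At least $2nj$ branch sets avoid $Z\cup Q$, and hence avoid $D$. A separation $(A,B)$ of $G-Z-D$ violating the hypothesis of (RS) for $Q$ would extend to the separation $(A\cup D,B)$ of $G-Z$, contradicting (1) with $W=A\cap B$. ∎

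## 4. Large complete bipartite subgraphs

We now prove the second half of Theorem 2. Let $G$ and $X$ be as in that theorem. Suppose that a set $P$ of $s-2$ vertices has a set $T$ of common neighbours that is sufficiently large in terms of $s$ and $k$. We take $T$ to contain *all* the common neighbours, and call them *terminals*. Put $H=G-P$ and $q=\binom{s-2}{2}$.

We use two observations.

**(A)** Let $D\subseteq V(H)$ be nonempty with $|N_H(D)|\le4$. Suppose that each vertex of $D$ has at most two neighbours in $N_H(D)$, and each terminal in $D$ has at most one. Then $D$ is an island, because non-terminals have at most $s-3$ neighbours in $P$. In particular, $D$ meets $X$.

**(B)** A cycle of $H$ containing at least three terminals misses fewer than $q$ terminals. Otherwise, $P$ and three terminals on the cycle are the branch vertices of a $K_{s+1}$-subdivision, in which the pairs in $P$ are joined through missed terminals.

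### Step 1. No cycle of $H$ contains three terminals

Suppose that a cycle $O$ does. By (B), it contains $n>|T|-q$ terminals $t_1,\dots,t_n$, in cyclic order.

An *ear* is a path in $H$ with distinct ends on $O$ and no other vertex or edge in $O$. Its ends divide $O$ into two arcs, one of which has at least $q$ terminals in its interior. By (B), the other arc contains at most two terminals, counting its ends. Call that arc the *span* of the ear. The ear *jumps* the interior vertices of its span.

An ear jumping $t_i$ has its ends strictly between $t_{i-2}$ and $t_{i+2}$. If $i$ and $i'$ have cyclic distance at least $6$, then ears jumping $t_i$ and $t_{i'}$ are disjoint. Otherwise their union would contain an ear with at least three terminals on each of its arcs.

If there were $q$ jumped terminals with indices at pairwise cyclic distance at least $6$, replacing the spans by the ears would give a cycle contradicting (B). So fewer than $11q$ terminals are jumped. As $n$ is large, $O$ has $k+1$ disjoint arcs of the form $t_i\dots t_{i+4}$ whose ends are not jumped.

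For such an arc, let $D$ be the component of $H-\{t_i,t_{i+4}\}$ containing its interior. Since neither end is jumped, $D$ contains no other vertex of $O$. The $k+1$ sets $D$ are therefore disjoint.

No $v\in D$ is adjacent to both $t_i$ and $t_{i+4}$. Otherwise the path $t_ivt_{i+4}$ (if $v\notin O$), or one of its edges (if $v\in O$), would be an ear with at least three terminals on each arc. By (A), all $k+1$ sets $D$ meet $X$, a contradiction.

### Step 2. Some block of $H$ contains many terminals

By (A), $X$ meets every component of $H$, and every end-block with its cutvertex removed. So the block–cutvertex forest has at most $k$ nodes of degree at most one.

If this forest were large, it would contain a long path of nodes of degree two. On such a path, the union of three consecutive blocks, with the two outer cutvertices removed, satisfies (A). We would obtain $k+1$ disjoint sets meeting $X$.

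Thus the number of blocks is bounded in terms of $k$, and some 2-connected block $B$ contains many terminals.

### Step 3. There is a long ladder with a terminal on every rung

We construct trees $F_1,F_2\subseteq B$ and a set $T'$ that is simultaneously

* the leaf set of each tree,
* the set $V(F_1)\cap V(F_2)$, and
* the set of terminals in $F_1\cup F_2$.

Start with the two arcs of a cycle between two terminals of $B$. Suppose that some terminal $v$ of $B$ is not in $T'$. By 2-connectivity, there is a path $R$ through $v$ with distinct ends $x,y$ in $F_1\cup F_2$ and no other vertex there.

Suppose $x,y$ lie in the same tree, say $F_1$. Extend $xF_1y$ to a path between leaves $b,b'$, replace $xF_1y$ by $R$, and add $bF_2b'$. This gives a cycle through $b,b',v$, contrary to Step 1.

So we may assume $x\in F_1-T'$ and $y\in F_2-T'$. For any $b\in T'$, the cycle $R\cup xF_1b\cup bF_2y$ shows that $v$ is the only terminal on $R$. Add $xRv$ to $F_1$ and $vRy$ to $F_2$. Continuing in this way, we reach $T'=T\cap V(B)$.

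Both trees have maximum degree less than $s+q$. To see this, suppose $z$ has degree at least $s+q$ in $F_1$, and choose leaves $b_1,\dots,b_{s+q}$ in distinct components of $F_1-z$. Take $P\cup\{z,b_1,b_2\}$ as branch vertices. Join $z$ to $b_1,b_2$ in $F_1$, and join $b_1$ to $b_2$ in $F_2$. Join $z$ to $P$ through $s-2$ further leaves, and join the pairs in $P$ through the remaining $q$ leaves. With the edges from $b_1,b_2$ to $P$, this is a $K_{s+1}$-subdivision.

In a tree of bounded degree, any sufficiently large set of leaves has a large subset joined by disjoint paths to one path of non-leaves. (Take the minimal subtree containing the set, suppress its vertices of degree two, and choose a long path.) Apply this to $F_1$, then to the resulting set of leaves in $F_2$, and then apply the Erdős–Szekeres monotone subsequence theorem.

We obtain two disjoint paths, the *rails*, joined by many disjoint paths $R_1,R_2,\dots$, the *rungs*. The rungs meet the rails only at their ends and occur in the same order on both rails. Each rung has a terminal in its interior.

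### Step 4. The ladder gives a contradiction

Let $O_i$ be the cycle formed by $R_{2i-1}$, $R_{2i}$ and the rails. There are not three disjoint $O_i$–$O_{i+1}$ paths in $H$. If there were, their ends would divide $O_i$ into three arcs, two of which together contain both terminals of $O_i$. These two arcs, two of the paths, and a suitable arc of $O_{i+1}$ would form a cycle with at least three terminals.

By Menger's theorem, a set $S_i$ of at most two vertices meets all $O_i$–$O_{i+1}$ paths. It must consist of one vertex from each of the two rail segments joining $R_{2i}$ to $R_{2i+1}$. Hence $S_i$ separates, in $H$, the rail vertices before it from those after it.

For $i$ divisible by $3$, let $D_i$ be the component of $H-(S_i\cup S_{i+3})$ containing the rail vertices strictly between $S_i$ and $S_{i+3}$. These vertices are connected through $R_{2i+2}$. The set $D_i$ contains no other rail vertex, so the $D_i$ are disjoint. Fix one that avoids $X$.

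Every $S_i$–$S_{i+3}$ path in $H$ meets both $S_{i+1}$ and $S_{i+2}$. So no vertex of $D_i$ has neighbours in both $S_i$ and $S_{i+3}$. By (A), some terminal $v\in D_i$ is adjacent to both vertices of one of these sets, say $S_i$.

Take a shortest path in $D_i$ from $v$ to the rails, ending at $u$. Replace the rail segment from $S_i$ to $u$ by an edge to $v$ followed by this path. The rungs $R_{2i-1}$ and $R_{2i+8}$ avoid $D_i$. Together with the modified rails, they form a cycle with three terminals. This contradicts Step 1 and proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let $S$ be a graph with lists $L(v)$. A *trimming* deletes some colours from each list. A *cluster* of colour $c$ is a component of the subgraph induced by the vertices whose lists still contain $c$.

**Theorem 5.** *For all $h,\Delta,m$ there is $C$ with the following property. If $S$ has no $K_h$ minor, maximum degree at most $\Delta$, and lists of size at most $m$, then one can delete at most two colours from each list so that all clusters have size at most $C$.*

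We first deduce Theorem 3, using a light-edge argument of the kind in [9, 18].

**Proof of Theorem 3.** Choose $d\ge1$ such that all $K_h$-minor-free graphs are $d$-degenerate. Put
$$\gamma=1+d+2^dt,\qquad \Delta=4\gamma d,\qquad n_0=2\gamma k.$$

We claim that every subgraph $G'$ containing $X$ and having $n>n_0$ vertices has one of the following:

1. a vertex outside $X$ of degree at most $a-1$;
2. an edge whose ends are outside $X$ and have degree at most $\Delta$.

Suppose not. Let $B$ consist of $X$ and the vertices of degree greater than $\Delta$ in $G'$. Then $|B|\le k+2dn/\Delta$. The remaining vertices form an independent set $I$, and each has at least $a$ neighbours in $B$.

Assign distinct pairs of vertices of $B$ to as many vertices of $I$ as possible, with each vertex receiving a pair of its neighbours. The assigned pairs are the edges of a minor $G''$ of $G'$ on vertex set $B$, so there are at most $d|B|$ of them. The neighbourhood of each unassigned vertex is a clique of $G''$. There are at most $2^d|B|$ cliques of size $a$ in $G''$, and each has fewer than $t$ common neighbours in $G'$. Therefore $n\le\gamma|B|\le\gamma k+n/2$, a contradiction. This proves the claim.

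Starting from $G$, repeatedly delete a vertex as in 1 or an edge as in 2, until the remaining vertex set $Y\supseteq X$ has size at most $n_0$. Let $S$ be the graph on $V(G)\setminus X$ formed by the edges deleted under rule 2. It has maximum degree at most $\Delta$, since a vertex has current degree at most $\Delta$ when it first loses an edge under that rule. Trim the lists of $S$ by Theorem 5, obtaining clusters of size at most $C_0$.

Colour each vertex of $Y\setminus X$ from its original list, avoiding the colours of its neighbours in $X$. Then colour the deleted vertices in reverse order from their trimmed lists. Each has at least $a$ colours available, so it can avoid the colours of the at most $a-1$ neighbours it had when deleted.

No edge leaving $X$ is monochromatic, and every monochromatic edge lies in $S$ or in $G[Y]$. Each monochromatic component of $G-Y$ thus lies in a cluster. So the clustering is at most $C_0+n_0(1+\Delta C_0)$. ∎

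To prove Theorem 5, we first allow more deletions but require them to be locally sparse. A trimming is *$(K,\rho)$-sparse* if at most $K$ distinct colours are deleted in total on any vertex set of diameter at most $\rho$.

A graph class is *$K$-good* if for all $\Delta,m,\rho\ge1$ there is $C$ with the following property. Every graph in the class with maximum degree at most $\Delta$ and lists of size at most $m$ has a $(K,\rho)$-sparse trimming with clusters of size at most $C$.

**Proposition 6.** *For every $h$, the class of $K_h$-minor-free graphs is $K$-good for some $K\ge1$.*

This is proved in Section 6. It is needed only for list colouring. If all lists are $\{1,\dots,m\}$, then deleting everything is $(m,\rho)$-sparse, and the next proof works with that trimming and $K=m$.

**Proof of Theorem 5.** Take $K$ from Proposition 6. Bonamy et al. [1] proved that $K_h$-minor-free graphs have asymptotic dimension at most $2$. Thus, for some $R=R(h,K)$, we can partition $V(S)$ into *cells* of diameter at most $R$, each of type 1, 2 or 3, so that distinct cells of the same type have distance greater than $2K$. We cut along concentric spheres around the cells, a standard device in dimension theory.

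Take an auxiliary $(K,3R+2)$-sparse trimming with bounded clusters. For a cell $\Pi$ of type 1 or 2, let $c_1,\dots,c_p$ be the colours that this trimming deletes on $N^{R+1}[\Pi]$. Then $p\le K$. Our actual trimming deletes $c_i$ from every vertex at distance exactly $i$ from $\Pi$. Each vertex loses at most one colour for each of the two types.

Let $\Gamma$ be a resulting cluster, of colour $c$. If $\Gamma$ meets only cells of type 3, it lies in one cell. If the auxiliary trimming deletes $c$ nowhere on $\Gamma$, then $\Gamma$ lies in an auxiliary cluster.

Otherwise, choose $u\in\Gamma$ at which the auxiliary trimming deletes $c$. Follow a path in $\Gamma$ from $u$ until it first reaches a cell $\Pi$ of type 1 or 2. All earlier vertices lie in one cell of type 3, so $u\in N^{R+1}[\Pi]$. Hence $c$ is one of the colours cut around $\Pi$, and $\Gamma\subseteq N^K[\Pi]$.

Since $S$ has bounded degree, $\Gamma$ has bounded size in every case. ∎

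## 6. Proof of Proposition 6

We start with planar graphs and work up through the graph minor structure theorem, following the same outline as [1, 4]. Goodness is preserved under disjoint unions, and every class of graphs of bounded order is $0$-good.

**Lemma 7.** *Planar graphs are $588$-good.*

**Proof.** Fix $\Delta,m,\rho$, and let $S$ be planar with maximum degree at most $\Delta$. It is a subgraph of a plane triangulation of bounded degree whose outer face avoids $S$. To construct one, make $S$ connected with at least three vertices, insert a new cycle parallel to each facial walk, and triangulate the resulting annuli and discs by zigzags.

By the circle packing theorem, the triangulation is represented by discs with disjoint interiors, with adjacent vertices receiving tangent discs. Let $z_v$ and $r_v$ be the centre and radius for $v$. By the ring lemma [22], adjacent vertices of $S$ have radii of bounded ratio. So there is $\lambda=\lambda(\Delta,\rho)\ge2$ such that
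$$\operatorname{dist}_S(u,v)\le\rho\quad\Longrightarrow\quad r_u\le\lambda r_v\ \text{ and }\ |z_u-z_v|\le\lambda r_v.\tag{2}$$

The *level* of $v\in V(S)$ is the integer $l$ with $\lambda^{-l-1}<r_v\le\lambda^{-l}$. Levels of vertices at distance at most $\rho$ differ by at most one. Let $m'=m'(\Delta,m,\rho)$ bound the number of colours in the lists on a ball of radius $\rho$. Put
$$w=10(4\lambda^2m')^3,\qquad M=\lceil9w^2\lambda^2m\rceil.$$

*Band $i$* consists of the vertices with levels in $[iM,(i+2)M)$. We describe the deletions for band $0$, in which all radii are at most $1$. The other bands are treated identically after rescaling by $\lambda^{iM}$.

For each lattice point $p\in w\mathbb Z^2$, let $V_p$ be the set of vertices in the band with $|z_v-p|\le2w$. Comparing areas gives
$$\sum_{v\in V_p}r_v^2\le9w^2.\tag{3}$$
For each $p$ we make two kinds of deletions.

*Circles.* Choose a radius $R_c\in[w,2w]$ uniformly and independently for each colour $c$. Say that $c$ *threatens* $v\in V_p$ if it occurs in a list within distance $\rho$ of $v$ and
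$$\bigl||z_v-p|-R_c\bigr|\le2\lambda^2r_v.$$
By (3), the expected number of vertices threatened by at least three colours is at most
$$\sum_{v\in V_p}(4\lambda^2m'r_v/w)^3\le9(4\lambda^2m')^3/w<1.$$
Fix radii for which there is no such vertex. Delete $c$ from every $u\in V_p$ with $\bigl||z_u-p|-R_c\bigr|\le\lambda r_u$. By (2), a colour deleted at $u$ threatens every vertex of $V_p$ within distance $\rho$ of $u$. So this step deletes at most two colours on any set of diameter at most $\rho$.

*Levels.* By (3), at most $M$ colours occur in the lists of level-$0$ vertices of $V_p$. Assign them distinct levels in $[0,M)$, and delete each from all vertices of $V_p$ at its assigned level. This deletes at most two more colours on any set of diameter at most $\rho$.

Such a set meets at most three bands. By (2) and $\lambda\le w$, it meets at most $49$ sets $V_p$ in each band. As $3\cdot49\cdot4=588$, the trimming is $(588,\rho)$-sparse.

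Let $\Gamma$ be a connected subset of a cluster of colour $c$, contained in band $0$. Choose $v\in\Gamma$ and a lattice point $p$ with $|z_v-p|<w$. No edge $uu'$ of $\Gamma$ satisfies $|z_u-p|<R_c\le|z_{u'}-p|$, since $c$ would then have been deleted at $u$. Thus $\Gamma\subseteq V_p$, and (3) gives $|\Gamma|\le9w^2\lambda^{4M}$. Moreover, if $\Gamma$ meets level $0$, it misses the level assigned to $c$.

It follows that no cluster meets both level $iM$ and level $(i+1)M$. A minimal path between them would lie in band $i$ and meet every intermediate level. So each cluster lies in a single band, and has bounded size. ∎

**Lemma 8.** *Suppose that each graph $S$ in a class has a specified vertex set $R$ such that:*

* *the graphs $S-R$ form a $K_1$-good class;*
* *for all $r,\Delta$, the graphs $S[N^r[R]]$, over those $S$ of maximum degree at most $\Delta$, form a $K_2$-good class.*

*Then the class is $(K_1+K_2)$-good. In particular, adding a bounded number of vertices preserves $K$-goodness.*

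**Proof.** Take a $(K_1,\rho)$-sparse trimming of $S-R$ with clusters of size at most $C_1$. Keep only its deletions outside $N^\rho[R]$. Each cluster in $S$ now has size at most $C_1$ or lies in $N^r[R]$, where $r=\rho+C_1$.

Next take a $(K_2,\rho)$-sparse trimming of $S[N^{r+\rho}[R]]$ with bounded clusters, and add its deletions on $N^r[R]$. All clusters are now bounded.

For each of the two trimmings, the $\rho$-ball in $S$ around a retained deletion lies in the subgraph that was trimmed. So their union is $(K_1+K_2,\rho)$-sparse. ∎

In a tree-decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is the subgraph it induces, with each of its adhesion sets made into a clique.

**Lemma 9.** *Let $\mathcal A$ be a $K$-good class closed under subgraphs, and fix $b\ge1$. The graphs having a tree-decomposition with adhesion sets of size at most $b$ and torsos in $\mathcal A$ form a $(K+1)$-good class. In particular, every class of bounded treewidth is $1$-good.*

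**Proof.** Let $S$ be a connected graph of this kind, with decomposition tree $T$ and maximum degree at most $\Delta$. Put $y=2b\Delta$. We partition $S$ recursively, in the manner of [5].

At each stage we have a connected induced subgraph $J$ and a nonempty set $Y_J\subseteq V(J)$ of size at most $y$. This set contains every vertex of $J$ with a neighbour outside $J$. Initially $J=S$, and $Y_J$ is a single vertex.

Choose a set $I$ of at most $2y$ nodes of $T$ whose bags cover $Y_J$, such that every component of $T-I$ has at most two neighbours in $I$. To do so, root $T$, choose one node for each vertex of $Y_J$, and close under least common ancestors. The *part* $B_J$ consists of the vertices of $J$ in these bags.

The *children* of $J$ are the components $J'$ of $J-B_J$. The vertices of a child $J'$ occur in bags of only one component of $T-I$. So $N(J')\subseteq B_J$ lies in at most two adhesion sets. Let $Y_{J'}$ consist of the at most $y$ vertices of $J'$ with a neighbour in $B_J$, and recurse.

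Give the vertices of $B_J$ the depth of $J$ in this recursion. Every edge lies within a part, or joins the parts of a parent and a child.

Let $S_J$ be $S[B_J]$ with $N(J')$ made into a clique for each child $J'$. Its maximum degree is at most $y$. Consider the first edge of each path of $T$ from one node of $I$ to another, and let $E$ be the union of the adhesion sets of these edges. Then $|E|\le4y^2b$, and the following hold.

* Each vertex of $B_J\setminus E$ lies in exactly one bag of $I$.
* Two such vertices that are adjacent in $S$ lie in the same bag of $I$.
* The neighbourhood of each child lies in $E$ or in a single adhesion set at a node of $I$.

Thus every component of $S_J-E$ is a subgraph of a torso. By Lemma 8, the graphs $S_J$ form a $K$-good class.

*First deletions.* Take a $(K,\rho)$-sparse trimming of each $S_J$ with bounded clusters. Cancel its deletions within distance $\rho$ of $Y_J$ in $S$. This affects boundedly many vertices, so clusters in $S_J$ still have size at most some constant $C_1$.

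The $\rho$-ball around a retained deletion in $B_J$ lies in $J$. Hence two retained deletions at distance at most $\rho$ in $S$ belong to the same part $B_J$, and have distance at most $\rho$ in $S_J$. Together, these deletions are therefore $(K,\rho)$-sparse in $S$.

*Second deletions.* Put $M=(my+1)(\rho+1)$. For each $J$ whose depth $d$ is divisible by $M$, let $c_1,\dots,c_p$ be the colours in the lists on $Y_J$, so that $p\le my$. Delete $c_i$ from all vertices of $J$ at depth $d+i(\rho+1)$. Two such deletions at distance at most $\rho$ have the same depth and come from the same $J$. So these deletions are $(1,\rho)$-sparse.

Let $\Gamma$ be a resulting cluster, and let $d$ be divisible by $M$. Then $\Gamma$ cannot meet both a depth less than $d$ and a depth at least $d+M$. Otherwise, for some $J$ of depth $d$, it would contain a path in $J$ from $Y_J$ through all the intermediate depths, contrary to the second deletions. Thus $\Gamma$ meets at most $2M$ depths.

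For every $J$, the graph $\Gamma\cap J$ has at most $y$ components. Each meets $B_J$ in a subset of one cluster of $S_J$, so $|\Gamma\cap B_J|\le yC_1$. The parts meeting $\Gamma$ therefore form a rooted tree of height at most $2M$, with at most $\Delta yC_1$ children per node. Hence $|\Gamma|$ is bounded. ∎

**Proof of Proposition 6.** First consider a connected graph $S$ of Euler genus at most $g$, with a breadth-first layering. There is a set $R$ with at most $2g$ vertices in each layer such that $S-R$ is planar (see [7]). If $S$ has bounded degree, then $N^r[R]$ has boundedly many vertices in each layer, so it induces a graph of bounded pathwidth. By Lemmas 7–9, graphs of Euler genus at most $g$ are $589$-good.

By the graph minor structure theorem [21], there is $b=b(h)$ such that every $K_h$-minor-free graph has a tree-decomposition with adhesion sets of size at most $b$ and *$b$-almost embeddable* torsos. This means that, after deleting at most $b$ vertices, a torso has the form $S=G_0\cup G_1\cup\dots\cup G_b$, where:

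* $G_0$ is embedded in a surface of Euler genus at most $b$.
* The *vortices* $G_1,\dots,G_b$ are pairwise disjoint and possibly empty. They are associated with disjoint discs whose interiors avoid $G_0$.
* Each vortex meets $G_0$ in vertices $x_1,\dots,x_n$, in this order on the boundary of its disc. It has a path-decomposition $(X_1,\dots,X_n)$ with $x_j\in X_j$ and $|X_j|\le b$.

For a graph $S$ of this form, let $R$ be the set of all vortex vertices. Then $S-R$ has bounded genus. We check that $S[N^r[R]]$ has treewidth bounded in terms of $b$ and $r$.

In each disc, add to $G_0$ the path $x_1\dots x_n$ and a new vertex adjacent to all the $x_j$. The vertices within distance $r+1$ of the new vertices induce a graph of bounded genus whose components have bounded diameter. This graph has bounded treewidth [10]. Replacing each $x_j$ by $X_j$ in every bag gives a bounded-width tree-decomposition of a supergraph of $S[N^r[R]]$, as required.

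By Lemmas 8 and 9, $b$-almost embeddable graphs are $590$-good. So are their subgraphs, which become $b$-almost embeddable when the missing vertices are restored as isolated vertices. A final application of Lemma 9 shows that $K_h$-minor-free graphs are $591$-good. ∎

This completes the proofs of Theorems 5, 3 and 1.
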